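# Deciding algebraic integrability: a solution of Poincaré's problem on first-order differential equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that decides whether the general solution of a first-order algebraic differential equation is algebraic. This answers the question raised by Poincaré in 1891 and by Painlevé. The main step is a dichotomy with explicit constants: an algebraically integrable foliation has either leaves of bounded degree or an algebraic integrating factor of bounded degree. Together with a theorem of Cousin, Lins Neto and Pereira, this shows that the existence of a Liouvillian, or of an elementary, first integral of a planar polynomial vector field is also decidable.

## 1. Introduction

Srinivasan [Sr1] proved that an intermediate differential field of an iterated antiderivative extension is again such an extension. That theorem and its successors [Sr2, KRS], like those of Prelle–Singer [PrS] and Singer [Si], describe the shape that a solution in closed form must have. They do not say how to recognise whether a given equation has one. For nonlinear equations even the most basic case, posed by Poincaré [Po], has remained open:

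> Can one decide whether the general solution of $y'=A(x,y)/B(x,y)$, with $A,B$ polynomials, is algebraic?

Painlevé [Pa] asked the same for any irreducible equation $P(x,y,y')=0$. Such an equation defines the foliation $dy-p\,dx=0$ on the surface $P(x,y,p)=0$. The question is therefore whether a foliation on a projective surface is *algebraically integrable*, that is, has a nonconstant rational first integral.

### Previous results

Poincaré observed that it suffices to bound the degree of the general leaf. Given a degree bound, there are efficient algorithms [CC]. For a foliation of degree $r$ on $\mathbb P^2$, the following was known.

- An invariant curve has degree at most $r+2$ if it is nodal (Cerveau–Lins Neto [CL]) or contains no dicritical singularity (Carnicer [Ca]).
- There is no bound in terms of $r$ and the analytic types of the singularities (Lins Neto [LN]).
- Integrability is decidable when there is one dicritical divisor, or when the cone of curves of the dicritical resolution is polyhedral (Galindo–Monserrat [GM1, GM2]).
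- For non-isotrivial fibrations of genus at least 2, the degree is bounded in terms of $r$ and the genus (Pereira–Svaldi [PSv], following [Pe2]; see also Vassiliadis [Va]). For prescribed genus other than 1 there is an algorithm, inconclusive in one case [GMP]. But the genus is not known in advance. Lü and Tan [LT] bound it for foliations of general type with slope less than 4.
- Liouvillian integrability can be tested for foliations *known not to be algebraically integrable* (Cousin–Lins Neto–Pereira [CLP]).

### New results

**Theorem A.** *There is an algorithm which, given a foliation on a projective surface defined over an explicitly given finitely generated field of characteristic zero, decides whether it is algebraically integrable, and if so computes a rational first integral.*

There is no hypothesis on the surface, the singularities or the genus.

**Theorem B.** *There are algorithms which decide whether a planar polynomial vector field with coefficients in $\overline{\mathbb Q}$ has a Liouvillian first integral, and whether it has an elementary first integral.*

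Both rest on a geometric theorem. Write $K_{\mathcal F}=T_{\mathcal F}^*$ and $N_{\mathcal F}$ for the canonical and normal bundles of a foliation $\mathcal F$ (see [Br]). Call a nonzero rational $n$-differential $\theta$ on a curve *Euclidean* if, on the cover obtained by extracting its $n$-th root, $\theta^{1/n}$ is either a holomorphic form on an elliptic curve or a form $c\,dz/z$ on $\mathbb P^1$.

**Theorem C.** *Let $f:X\to B$ be a surjective morphism with connected fibres from a smooth complex projective surface to a smooth curve. Let $\mathcal F$ be the foliation by its fibres, let $F$ be a fibre, and let $H$ be a base-point-free divisor with $H^2>0$. Put*
$$d=H\cdot F,\qquad \kappa=(K_{\mathcal F}+H)\cdot H,\qquad \nu=N_{\mathcal F}\cdot H,\qquad \beta=-N_{\mathcal F}^2 .$$
*Then $\kappa,\beta\ge0$, and at least one of the following holds.*

1. $d\le 84|\nu|+1764\,\kappa\beta$.
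2. *There is a Euclidean $n$-differential $\theta$ on $B$, with $n\in\{1,2,3,4,6\}$, such that the zero divisor $Z$ of the rational section $f^*\theta$ of $(N_{\mathcal F}^*)^{\otimes n}$ satisfies $H\cdot Z\le 84\,n\kappa\beta$.*

The numbers $\kappa,\nu,\beta$ can be computed from the differential equation without knowing $f$.

To state the planar case, let $\mathcal F$ be a foliation of degree $r$ on $\mathbb P^2$, given by a homogeneous 1-form $\Omega$ with coprime coefficients of degree $r+1$. For each centre $p$ of a reduction of its singularities, take a local defining form with an isolated zero at $p$. Let $\ell_p$ be the order of its pull-back along the exceptional curve of the blow-up of $p$. Put
$$\beta=\sum_p\ell_p^2-(r+2)^2 .$$

**Corollary D.** *If $\mathcal F$ has a rational first integral, then either it has one of degree at most $84(r+2)+1764\,r\beta$, or $(P/Q)^{1/n}\,\Omega$ is closed for some $n\in\{1,2,3,4,6\}$ and nonzero homogeneous polynomials $P,Q$ with*
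$$\deg P\le 84\,nr\beta,\qquad \deg Q=\deg P+n(r+2).$$
*Moreover, for fixed $r$ and $b$, every foliation in the Zariski closure of the set of algebraically integrable foliations of degree $r$ with $\beta\le b$ has an algebraic integrating factor.*

Lins Neto's families, whose members share an integrating factor, show that the second alternative cannot be omitted. The corollary says that this is the only way in which a bound in terms of $r$ and local data can fail. Its last assertion proves the Pereira–Svaldi conjecture on this Zariski closure [PSv, Conjecture 1.1] for bounded $\beta$. They proved it for bounded genus.

The solution has the form that Painlevé predicted [Pa, pp. 216–217; quoted in [CLP]]. One either settles the question directly or reduces the equation to a quadrature. In the second case one must recognise whether an abelian integral has only one or two periods.

### Method and scope

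The new ingredient is Proposition 2.1. It forces the components of a singular fibre to have nearly the same reciprocal multiplicity, on average. The base then behaves like an orbifold whose Euler characteristic is close to $\nu/d$, and orbifolds with Euler characteristic close to zero are easily listed.

Proposition 2.1 comes from the Hodge index theorem applied to a tautological section, as in the theory of Néron–Tate heights. It was suggested by inequalities of Moriwaki [Mo] and Zhang [Zh], which restrict fibres that split into two parts of large genus. Those inequalities are not used in the proof.

The name "Poincaré problem" is also given to bounding the degree of an isolated invariant curve of a non-integrable foliation. We do not solve that problem, and we make no claim that our algorithms are efficient.

## 2. An inequality for singular fibres

In Sections 2 and 3 we keep the notation of Theorem C. By the Hodge index theorem, $d>0$. For $s\in B$ write
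$$F_s=f^*s=\sum_{C\subset F_s}m_C\,C,\qquad F_s^{\rm red}=\sum_{C\subset F_s}C,\qquad d_C=H\cdot C\ge 0 .$$
Recall Zariski's lemma: a $\mathbb Q$-divisor $U$ supported on $F_s$ has $U^2\le0$, with equality only if $U$ is a multiple of $F_s$.

**Proposition 2.1.** *Let $S\subset B$ be finite, possibly empty. For each $s\in S$ let $U_s=\sum_{C\subset F_s}a_CC$ be a nonzero $\mathbb Q$-divisor with $H\cdot U_s=0$. Then $q_s:=-U_s^2>0$, and*
$$\sum_{s\in S}\frac1{q_s}\sum_{C\subset F_s}\frac{a_C^2\,d_C}{m_C}\ \le\ K_{\mathcal F}\cdot H+\frac{H^2}{d}\ \le\ \kappa .$$

*Proof.* Since $H\cdot F_s>0$, the divisor $U_s$ is not a multiple of $F_s$. Hence $q_s>0$. The second inequality is clear.

**A base change.** By Bertini's theorem, choose a smooth irreducible curve $E\in|H|$ that avoids the singular points of all reduced fibres, and is transverse to the components of all singular fibres and of all $F_s$ with $s\in S$. The map $f|_E:E\to B$ has degree $d$. Each of these components $C$ meets $E$ in $d_C$ points, and $f|_E$ has ramification index $m_C$ at each of them.

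The surface $X\times_BE$ is flat over $E$ with smooth connected general fibre, so it is integral. Let $Y$ be the minimal resolution of its normalisation, with projections
$$\pi:Y\to X,\qquad g:Y\to E .$$
The map $\pi$ has degree $d$. The diagonal $e\mapsto(e,e)$ lifts to a section $\Delta\subset Y$ of $g$, and $\pi$ maps $\Delta$ isomorphically onto $E$.

**The self-intersection of the section.** We claim that
$$\Delta^2=-K_{\mathcal F}\cdot H. \tag{2.1}$$
Let $e\in E$. If $f$ is a submersion at $e$, then $X\times_BE$ is smooth at $(e,e)$, and $\pi$ maps the germ of the fibre of $g$ isomorphically onto the germ of the leaf through $e$.

Otherwise $e$ lies on a component of multiplicity $m>1$. There are local analytic coordinates $(x,y)$ with $f=y^m$, and $t=y|_E$ is a coordinate on $E$ by transversality. Locally $X\times_BE=\{(x,y,t):y^m=t^m\}$. Its normalisation is the disjoint union of the smooth sheets $y=\zeta t$ with $\zeta^m=1$, and $\Delta$ lies on the sheet $y=t$. So again $\pi$ maps the germ of the fibre of $g$ at the point of $\Delta$ isomorphically onto the germ of the leaf.

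Thus $d\pi$ identifies $T_{Y/E}|_\Delta$ with $T_{\mathcal F}|_E$. The first bundle is the normal bundle of $\Delta$, which proves (2.1).

**Vertical divisors.** Let $s\in S$, and let $e\in E$ lie on $C\subset F_s$. Let $U_e$ be the part of $\pi^*U_s$ supported on $g^{-1}(e)$.

Take a small disc $W$ around $s$, and let $W_e$ be the component of $(f|_E)^{-1}(W)$ containing $e$. The map $\pi:g^{-1}(W_e)\to f^{-1}(W)$ is proper of degree $m_C$, and $U_e$ is the pull-back of $U_s$ under it. Hence $\pi_*U_e=m_CU_s$, and the projection formula gives
$$U_e\cdot\pi^*H=0,\qquad U_e^2=U_e\cdot\pi^*U_s=-m_Cq_s .$$
Also $U_e\cdot\Delta=a_C$, since this is the local intersection number of $U_s$ and $E$ at $e$. Distinct points $e$ give divisors $U_e$ with disjoint supports.

**The Hodge index theorem.** Put $c_e=a_C/(m_Cq_s)$ and
$$D=\Delta-\frac1d\,\pi^*H+\sum_ec_eU_e ,$$
where $e$ runs over the points of $E$ above $S$. A general fibre $G$ of $g$ has $G^2=0$ and $D\cdot G=1-1=0$. By the Hodge index theorem, $D^2\le0$. Since $\Delta\cdot\pi^*H=H^2$ and $(\pi^*H)^2=dH^2$, this reads
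$$0\ \ge\ -K_{\mathcal F}\cdot H-\frac{H^2}d+\sum_e\bigl(2c_ea_C-c_e^2m_Cq_s\bigr)
=-K_{\mathcal F}\cdot H-\frac{H^2}d+\sum_e\frac{a_C^2}{m_Cq_s}.$$
Each component $C$ contributes $d_C$ points $e$, and the result follows. ∎

**Example.** Take a general pencil of conics, with its four base points blown up and $H$ the class of a line. Then $K_{\mathcal F}\cdot H+H^2/d=3/2$. Each of the three singular fibres $C+C'$ contributes $2/4$ to the left side when $U_s=C-C'$. So equality can occur in the first inequality.

## 3. Proofs of Theorem C and Corollary D

Let $S$ be the set of critical values of $f$, and let $g_B$ be the genus of $B$. At a general point of a component $C$, the form $df$ vanishes to order $m_C-1$. This gives the classical formula
$$N_{\mathcal F}^*=f^*K_B+\sum_{s\in S}\bigl(F_s-F_s^{\rm red}\bigr). \tag{3.1}$$

### Step 1: the reciprocal multiplicities have small variance

Give each component $C\subset F_s$ the weight $w_C=m_Cd_C$. The weights in each fibre sum to $d$. Define
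$$\tau_s=\frac1d\sum_{C\subset F_s}\frac{w_C}{m_C}=\frac{H\cdot F_s^{\rm red}}d,\qquad
V_s=\sum_{C\subset F_s}w_C\Bigl(\frac1{m_C}-\tau_s\Bigr)^2 .$$

Put $U_s=F_s^{\rm red}-\tau_sF_s$ and $q_s=-U_s^2=-(F_s^{\rm red})^2\ge0$. Squaring (3.1) gives $\sum_sq_s=\beta$, so $\beta\ge0$.

We have $H\cdot U_s=0$. The coefficients $a_C=1-\tau_sm_C$ of $U_s$ satisfy $\sum_Ca_C^2d_C/m_C=V_s$. In particular $V_s=0$ when $U_s=0$. Proposition 2.1 gives
$$\sum_{U_s\ne0}\frac{V_s}{q_s}\le\kappa .$$
Hence $\kappa\ge0$, and by the Cauchy–Schwarz inequality
$$\sum_sV_s\ \le\ \Bigl(\sum_s\sqrt{V_s}\Bigr)^2\ \le\ \kappa\beta. \tag{3.2}$$

### Step 2: an orbifold structure on the base

Among the multiplicities $m_C$ occurring in $F_s$, let $e_s$ be one whose reciprocal is closest to $\tau_s$. Since the weights sum to $d$,
$$d\Bigl(\frac1{e_s}-\tau_s\Bigr)^2\le V_s. \tag{3.3}$$
Since $\tau_s$ is the weighted mean of the numbers $1/m_C$,
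$$\sum_{C\subset F_s}w_C\Bigl(\frac1{m_C}-\frac1{e_s}\Bigr)^2=V_s+d\Bigl(\tau_s-\frac1{e_s}\Bigr)^2\le2V_s. \tag{3.4}$$

Consider the orbifold Euler characteristic
$$\chi=2-2g_B-\sum_{s\in S}\Bigl(1-\frac1{e_s}\Bigr).$$
Intersecting (3.1) with $H$ gives $\nu/d=2-2g_B-\sum_s(1-\tau_s)$. Therefore, by (3.3) and (3.2),
$$\Bigl|\chi-\frac\nu d\Bigr|\le\sum_s\Bigl|\frac1{e_s}-\tau_s\Bigr|\le\sqrt{\frac{\kappa\beta}d}. \tag{3.5}$$

If $|\chi|\ge1/42$, then (3.5) gives
$$d\le42|\nu|+42\sqrt{\kappa\beta d}\le42|\nu|+\frac d2+\frac{42^2}2\kappa\beta .$$
This is alternative (1).

### Step 3: small Euler characteristic

Suppose now that $|\chi|<1/42$. We use the classical list of orbifold signatures, recording only the $e_s>1$.

A negative $\chi$ is at most $-1/42$, as in Hurwitz's bound. A positive $\chi$ occurs only for $g_B=0$ and the signatures
$$(\,),\quad(e),\quad(e,e'),\quad(2,2,e),\quad(2,3,3),\quad(2,3,4),\quad(2,3,5).$$
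The corresponding values are $2,\ 1+\frac1e,\ \frac1e+\frac1{e'},\ \frac1e,\ \frac16,\ \frac1{12},\ \frac1{30}$. Including the signatures with $\chi=0$, we are in one of these cases:

- $g_B=1$ and all $e_s=1$;
- $g_B=0$ and the signature is $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$;
- $g_B=0$ and the signature is $(e,e')$ or $(2,2,e)$, with $e,e'>42$.

Put $t_s=0$ if $e_s>42$, and $t_s=1/e_s$ otherwise. In the second case $e_s\le6$. In all three cases $\sum_s(1-t_s)=2-2g_B$, and the least common denominator $n$ of the $t_s$ lies in $\{1,2,3,4,6\}$. So there is a rational $n$-differential $\theta$ on $B$ with
$$\operatorname{div}\theta=\sum_sn(t_s-1)\,s .$$
Indeed, on $\mathbb P^1$ only the degree matters, and in genus one we take a holomorphic 1-form.

Let $B'\to B$ be the cover on which $\theta^{1/n}$ is defined. Its ramification index $\rho$ above $s$ is $e_s$ if $t_s\ne0$, and $1$ if $t_s=0$. The order of $\theta^{1/n}$ there is $\rho t_s-1$, which is $0$ or $-1$. Thus $\theta^{1/n}$ has no zeros and only simple poles. So either $B'$ is elliptic and there are no poles, or $B'=\mathbb P^1$ and there are two. Hence $\theta$ is Euclidean.

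The section $f^*\theta$ has no zeros or poles outside the fibres over $S$. Substituting $z=y^{m_C}$ in $z^{n(t_s-1)}dz^n$ shows that its order along $C\subset F_s$ is $n(m_Ct_s-1)$. Therefore
$$H\cdot Z=n\sum_s\sum_{C\subset F_s}w_C\max\Bigl(t_s-\frac1{m_C},\,0\Bigr).$$
In a nonzero term we have $t_s=1/e_s$ with $e_s\le6$ and $m_C>e_s$. Then
$$\frac1{e_s}-\frac1{m_C}\ge\frac1{e_s(e_s+1)}\ge\frac1{42}.$$
Using (3.4) and (3.2), we obtain
$$H\cdot Z\le42\,n\sum_s\sum_{C\subset F_s}w_C\Bigl(\frac1{e_s}-\frac1{m_C}\Bigr)^2\le84\,n\sum_sV_s\le84\,n\kappa\beta .$$
This is alternative (2), and Theorem C is proved. ∎

### Reduced models

By Seidenberg's theorem, finitely many blow-ups turn any foliation into one with only reduced singularities. At most two invariant curve germs pass through such a singularity [Br, Ch. 1].

**Lemma 3.1.** *An algebraically integrable foliation with reduced singularities on a smooth projective surface $X$ is the foliation by the fibres of a morphism $f:X\to B$ with connected fibres.*

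*Proof.* The rational first integrals form a field of transcendence degree one that is algebraically closed in $\mathbb C(X)$. Let $B$ be its smooth projective model. Infinitely many invariant curves would pass through any point of indeterminacy of $X\dashrightarrow B$. So this map is a morphism, and its fibres are connected by Stein factorisation. ∎

*Proof of Corollary D.* Apply Theorem C on the reduced model, with $H$ the pull-back of a line. Here $B=\mathbb P^1$, and $d$ is the degree of a first integral. The normal bundle is $(r+2)H-\sum\ell_pE_p$, where the $E_p$ are the total transforms of the exceptional curves. Also $K_{\mathcal F}\cdot H=r-1$. So $\kappa=r$, $\nu=r+2$, and $\beta$ is as stated.

In alternative (2), write $f^*\theta=(P/Q)\,\Omega^{\otimes n}$ with $P,Q$ coprime. Then $\deg P=H\cdot Z$, and $\deg Q$ is determined by homogeneity. An $n$-th root of $f^*\theta$ is locally pulled back from a curve, so it is closed.

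For the last assertion, note that in alternative (1) we can likewise write $df/f=(P/Q)\,\Omega$ with $\deg Q\le2d$. So in both alternatives there are nonzero $P,Q$ with
$$(Q\,dP-P\,dQ)\wedge\Omega+nPQ\,d\Omega=0,$$
where $(n,\deg P,\deg Q)$ lies in a finite set depending only on $r$ and $b$. For each such triple the equation defines a closed subset of a product of three projective spaces. Its projection to the space of forms $\Omega$ is closed. ∎

## 4. Recognising special closed forms

Let $k\subset\mathbb C$ be an explicitly given finitely generated field. We use the standard effective operations over $\bar k$:

- deciding first-order statements and finding $\mathbb Q$-linear relations;
- resolving singularities of surfaces and foliations;
- computing divisors, intersection numbers and spaces of sections.

We also need two known results about a smooth projective curve $\Gamma$ over $\bar k$ with Jacobian $J$.

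**(T)** *One can decide whether a given divisor class on $\Gamma$ has finite order.* This is due to Risch [Ri2]; see also [BD]. Good reduction in two different residue characteristics bounds the possible order.

**(E)** *One can compute matrices that span, over $\mathbb Q$, the image of $\operatorname{End}(J)\otimes\mathbb Q$ acting on $H^0(\Gamma,\Omega^1)$.* Over number fields see [Lo, CMSV]. In general, Poonen, Testa and van Luijk [PTL] compute the geometric Néron–Severi group of any smooth projective variety over $k$ that satisfies the Tate conjecture for divisors. For $\Gamma\times\Gamma$ that conjecture is a theorem of Faltings [FW, Ch. VI]. Knowing the rank, enumerate curves on $\Gamma\times\Gamma$ until their intersection matrix has that rank. These correspondences span $\operatorname{End}(J)\otimes\mathbb Q$, and they act on differentials by pull-back and trace.

The next lemma is a routine consequence.

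**Lemma 4.1.** *Let $\alpha\neq0$ be a closed rational 1-form on a smooth projective surface $X$, both defined over $\bar k$. Each of the following properties is decidable.*

- (a) *$\alpha$ is the pull-back of a holomorphic form under a morphism to an elliptic curve.*
- (b) *$\alpha=c\,dh/h$ with $c\in\mathbb C$ and $h\in\mathbb C(X)$.*
- (c) *$\alpha=dw_0+\sum_l b_l\,dw_l/w_l$ with $b_l\in\mathbb C$ and $w_0,w_l\in\mathbb C(X)$.*

*Proof.* Let $\Pi$ be the polar set of $\alpha$. Choose a smooth hyperplane section $\Gamma$ that meets $\Pi$ transversally at smooth points. Then
$$H_1(\Gamma\setminus\Pi,\mathbb Z)\to H_1(X\setminus\Pi,\mathbb Z)\quad\text{is surjective.} \tag{4.1}$$
Indeed, $H_1(\Gamma\setminus\Pi)\to H_1(\Gamma)\to H_1(X)$ is surjective by the Lefschetz theorem. The kernel of $H_1(X\setminus\Pi)\to H_1(X)$ is generated by small loops around the components of $\Pi$, and these loops can be drawn in $\Gamma$.

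*Property (a).* The form must be holomorphic. A nonzero holomorphic form, on $X$ or on $\Gamma$, is pulled back from an elliptic curve exactly when its periods lie in a lattice. By (4.1) it suffices to test $\alpha|_\Gamma$, which is nonzero.

We claim that $\alpha|_\Gamma$ passes this test if and only if some nonzero $T\in\operatorname{End}(J)\otimes\mathbb Q$ satisfies
$$T^*H^0(\Gamma,\Omega^1)\subset\mathbb C\,\alpha|_\Gamma .$$
Given such a $T$, an integer multiple of it is an endomorphism whose image is an elliptic curve, and $\alpha|_\Gamma$ is pulled back from that curve. Conversely, if $\alpha|_\Gamma$ comes from an elliptic quotient $J\to A$, compose this quotient with a nonzero homomorphism $A\to J$. By (E), the displayed condition is a system of linear equations in rational unknowns, so it is decidable.

*Properties (b) and (c).* Let $c_1,\dots,c_m$ be a basis of the additive group generated by the residues of $\alpha$. Write the residue divisor as $\sum c_jA_j$, with $A_j$ integral divisors. We claim that (c) is equivalent to the following condition:

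> Each $A_j$ is torsion in $\operatorname{Pic}X$, say $n_jA_j=\operatorname{div}h_j$, and the form $\alpha_0=\alpha-\sum_j(c_j/n_j)\,dh_j/h_j$ is the differential of a rational function.

This condition clearly implies (c). Conversely, assume (c), and extend $(c_j)$ to a basis of the $\mathbb Q$-span of the $c_j$ and the $b_l$. In this basis we can write $\alpha=dw_0+\sum_j(c_j/N)\,du_j/u_j$ for some integer $N\ge1$ and rational functions $u_j$. Comparing residues gives $\operatorname{div}u_j=NA_j$ for $j\le m$, and shows that the other $u_j$ are constant. So each $A_j$ is torsion and $\alpha_0=dw_0$. The same argument shows that (b) is equivalent to the condition with $m=1$ and $\alpha_0=0$.

It remains to test the condition. The residue divisor of a closed form has class zero in $H^2(X,\mathbb C)$, so a multiple of each $A_j$ lies in $\operatorname{Pic}^0X$. By the Lefschetz theorem, $\operatorname{Pic}^0X\to\operatorname{Pic}^0\Gamma$ is injective. Hence $A_j$ is torsion if and only if $A_j|_\Gamma$ is, and (T) applies. If all $A_j$ are torsion, we find $n_j$ and $h_j$ by enumeration.

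Finally, a closed rational form is exact if and only if its periods vanish. By (4.1) it suffices to test whether $\alpha_0|_\Gamma$ is exact. This is linear algebra, since the poles of a primitive are bounded by those of the form. ∎

## 5. Proof of Theorem A

We use two elementary facts.

**(F1)** *If $H$ is very ample on $X$ and $A$ is an effective divisor with $H\cdot A\le M$, then some member of $|MH|$ contains $A$.* To see this, take a finite linear projection $p:X\to\mathbb P^2$. Then $p^*p_*A\ge A$ and $p^*p_*A\sim(H\cdot A)H$. Add hyperplane sections as needed.

**(F2)** *A nonconstant first integral algebraic over $\mathbb C(X)$ yields a nonconstant rational one.* The coefficients of its minimal polynomial are first integrals, and they are not all constant.

### The algorithm

The input is a surface with a nonzero rational 1-form $\omega$ defining $\mathcal F$. Let $\delta\ne0$ be a rational vector field with $\omega(\delta)=0$.

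**Step 0.** Pass to a smooth projective model $X$ on which $\mathcal F$ has reduced singularities. Choose a very ample divisor $H$, and compute $\kappa,\nu,\beta$ as defined in Theorem C. If $\kappa<0$ or $\beta<0$, answer *no*. Otherwise put
$$D_0=84|\nu|+1764\,\kappa\beta,\qquad M=12\bigl(84\,\kappa\beta+H\cdot(\omega)_\infty\bigr),$$
where $(\omega)_\infty$ is the polar divisor of $\omega$.

**Step 1.** Let $\varphi_1,\dots,\varphi_N$ be a basis of $H^0(X,D_0H)$, regarded as rational functions. If the Wronskian $\det(\delta^{j-1}\varphi_i)$ is zero, answer *yes*. (This is the extactic test; see [Pe1].)

**Step 2.** Let $\mathcal R$ be the set of functions $R=P/Q$, with $P,Q\in H^0(X,MH)$ nonzero, such that
$$dR\wedge\omega+12R\,d\omega=0. \tag{5.1}$$
This equation says that $R^{1/12}\omega$ is closed. If $\mathcal R$ is empty, answer *no*. If it contains two non-proportional elements, answer *yes*. Both conditions are first-order statements about finitely many coefficients, so they are decidable, with the same answer over $\bar k$ and over $\mathbb C$.

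**Step 3.** Otherwise, find $R\in\mathcal R$ defined over $\bar k$. Construct a smooth projective model $X'$ of $\bar k(X)(R^{1/12})$, and put $\alpha=R^{1/12}\omega$. Answer *yes* if $\alpha$ has property (a) or (b) of Lemma 4.1, and *no* otherwise.

Every step terminates.

### Every answer "yes" is correct

In Step 1, the vanishing of the Wronskian means that the $\varphi_i$ are linearly dependent over $\ker\delta$. They are independent over $\mathbb C$, so $\ker\delta\ne\mathbb C$.

In Step 2, equation (5.1) shows that the quotient of two elements of $\mathcal R$ is a first integral.

In Step 3, either property gives a nonconstant first integral in $\mathbb C(X')$, and (F2) applies.

### An integrable foliation receives the answer "yes"

Suppose that $\mathcal F$ is algebraically integrable. By Lemma 3.1 it is given by a fibration $f:X\to B$, to which Theorem C applies. In particular the algorithm does not stop at Step 0.

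Suppose first that $d\le D_0$. By (F1), on each general fibre some nontrivial linear combination of the $\varphi_i$ vanishes. Since $\delta$ is tangent to the fibres, the Wronskian vanishes on every general fibre, and hence identically. Step 1 answers *yes*.

So if the algorithm reaches Step 2, alternative (2) holds. Define a rational function $R_0$ by
$$(f^*\theta)^{\otimes 12/n}=R_0\,\omega^{\otimes12}.$$
The form $R_0^{1/12}\omega$ is locally pulled back from $B$, so $R_0$ satisfies (5.1). The zero divisor of $R_0$ is at most $(12/n)Z+12(\omega)_\infty$, and therefore has $H$-degree at most $M$. By (F1) there is a nonzero $P\in H^0(X,MH)$ vanishing on it. Then $Q=P/R_0$ also lies in $H^0(X,MH)$. Hence $R_0\in\mathcal R$, and Step 2 does not answer *no*.

If the algorithm reaches Step 3, then $R$ is a constant multiple of $R_0$. So $\alpha^{\otimes n}$ is a constant multiple of the pull-back of $\theta$. It follows that $\mathbb C(X')$ contains the function field of the cover $B'$ on which $\theta^{1/n}$ is defined, and that $\alpha$ is a constant multiple of the pull-back of $\theta^{1/n}$. Since $\theta$ is Euclidean, $\alpha$ has property (a) or (b). Here we use that a rational map from a smooth surface to an elliptic curve is a morphism. Step 3 answers *yes*.

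Finally, a first integral over $\mathbb C$ yields one over $\bar k$, because existence in a given degree is a first-order condition. So after an answer *yes*, enumeration produces one. ∎

The genus of the general leaf can then be computed from the Stein factorisation. This also answers Painlevé's question of recognising that genus.

## 6. Proof of Theorem B

Let $\omega$ be a polynomial 1-form over $\overline{\mathbb Q}$, with coprime coefficients, that annihilates the given nonzero vector field. A first integral is *Liouvillian*, or *elementary*, if it lies in an extension of that kind of $(\mathbb C(x,y),\partial_x,\partial_y)$. We use three published results.

- **Singer [Si].** A Liouvillian first integral exists if and only if $d\omega=\eta\wedge\omega$ for some closed rational 1-form $\eta$.
- **Cousin–Lins Neto–Pereira [CLP, §1.2].** If there is a Liouvillian first integral but no rational one, then $\eta$ can be chosen with polar divisor of degree at most a constant that is effectively computable from the degree of the foliation and a reduction of its singularities.
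- **Prelle–Singer [PrS].** If there is an elementary first integral, then there is one of the form $w_0+\sum b_l\log w_l$, with $b_l\in\mathbb C$ and $w_0,w_l$ algebraic over $\mathbb C(x,y)$.

First apply Theorem A. If there is a rational first integral, both answers are *yes*. Assume from now on that there is none.

**Liouvillian first integrals.** Compute the bound of [CLP]. The existence of $\eta$ within that bound is a first-order condition on finitely many coefficients. So we can decide it, and find $\eta$ over $\overline{\mathbb Q}$ if it exists. If it does not exist, both answers are *no*.

**Elementary first integrals.** Suppose that $\eta$ has been found. Call a nonzero algebraic function $\rho$ an *integrating factor* if $\rho\omega$ is closed. The quotient of two integrating factors is a first integral. So by (F2), $\rho$ is unique up to a constant factor. Applying this to the conjugates of $\rho$ shows that $d\rho/\rho$ is rational.

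We first find $\rho$ or show that it does not exist. If it exists, then $\xi=\eta+d\rho/\rho$ is a closed rational form with $\xi\wedge\omega=0$. There are two possibilities, and each can be tested.

*Case $\xi=0$.* Then $\rho=\exp(-\int\eta)$. This function is algebraic exactly when $\eta$ has only simple poles on $\mathbb P^2$, with rational residues.

*Case $\xi\neq0$.* Write $\xi=\omega/u$ with $u$ rational. Then $1/u$ is an integrating factor, so $d\rho/\rho=-du/u$, and
$$du=u\eta-\omega. \tag{6.1}$$
Conversely, any rational solution $u$ of (6.1) is nonzero and makes $\omega/u=\eta-du/u$ closed.

Since (6.1) is linear, it has a rational solution over $\mathbb C$ only if it has one over $\overline{\mathbb Q}$. Its $dx$-component is a first-order linear differential equation in $x$ over the constant field $\overline{\mathbb Q}(y)$. The rational solutions of such an equation are computable [Ri1]. If there are any, they have the form $u_0+v(y)u_1$, where $u_1$ may be zero. Substituting in the $dy$-component and comparing coefficients in $x$ gives finitely many linear equations of order at most one for $v(y)$. These are solved in the same way.

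If there is no integrating factor, then by [PrS] there is no elementary first integral. Suppose that $\rho$ has been found. By [PrS] and uniqueness, an elementary first integral exists if and only if
$$\rho\omega=dw_0+\sum b_l\,dw_l/w_l$$
with $w_0,w_l$ algebraic. Taking traces, we may require these functions to lie in $\mathbb C(x,y,\rho)$. This is property (c) of Lemma 4.1 on a smooth projective model of that field, so it is decidable. ∎
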